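# Exact minimax estimation of rough volatility with leverage

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suppose that the log-volatility of an asset is a fractional Brownian motion with Hurst index $H$, and that the price is recorded at $n$ equidistant times. Chong, Hoffmann, Liu, Rosenbaum and Szymanski showed that the minimax rate for estimating $H$ is $n^{-1/(4H+2)}$, assuming that $H<3/4$ and that there is no leverage. We determine the exact asymptotic minimax risk for every $H\in(0,1)$, with an unknown leverage correlation $\rho\in(-1,1)$. We prove that the price experiment is locally asymptotically normal, compute the efficient information for $H$ in closed form, and construct one estimator that is efficient on the whole parameter space.

*MSC subject classifications.* Primary 62C20, 62F12; secondary 60G22, 60H07, 62M09.

*Keywords.* Rough volatility, leverage, local asymptotic normality, efficiency, Malliavin calculus.

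## 1. Introduction

### 1.1. Rough volatility

Since the empirical work of Gatheral, Jaisson and Rosenbaum [8], log-volatility has often been modelled by a fractional Brownian motion $W^H$ with a small Hurst index. In the basic model, the log-price satisfies
$$
S_t=S_0+\int_0^t\sigma_s\,dB_s,\qquad \sigma_t^2=\sigma_0^2\exp(\eta W^H_t). \tag{1}
$$
In pricing applications [1], the noise that drives $W^H$ is correlated with the Brownian motion $B$. This is the leverage effect. Only prices are recorded, so $H$ is the regularity of a hidden process. We ask for the smallest error with which it can be estimated.

### 1.2. Estimation of roughness in the literature

The rate $n^{-1/(4H+2)}$ was found for $H>1/2$ by Gloter and Hoffmann [9] under additive noise, and by Rosenbaum [14] for stochastic volatility. Szymanski [16] treated additive noise in the rough case.

Our starting point is the theorem of Chong, Hoffmann, Liu, Rosenbaum and Szymanski [6]. It states that this rate is minimax in Model (1), in the sense of tightness, when $H<3/4$ and $W^H$ is independent of $B$. In [7], the same authors obtain central limit theorems at this rate for $H<1/2$, in a semiparametric model that allows leverage. Chen, Cheng, Wang and Xiong [4] estimate an integrated leverage parameter at the same rate. Han and Schied [12] estimate $H$ from observations of the integrated variance. These works do not identify the optimal variance for price data.

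Sharp bounds are available for Gaussian observations. Local asymptotic normality (LAN) was proved by Brouste and Fukasawa [3] without noise, and by Chigansky and Kleptsyna [5] for a continuously observed mixed fractional Brownian motion. The closest result is that of Szymanski and Takabatake [17], who obtain LAN and efficient estimators under additive Gaussian noise. They study that experiment as a simplified version of the price model.

### 1.3. Results of the paper

*The exact risk.* We work with the prices themselves, for all $H\in(0,1)$ and with unknown leverage. We prove LAN and construct an efficient estimator whose normalised moments all converge. This gives the limit of the normalised minimax risk for every power loss. Already without leverage, the result replaces the rate in [6] by an exact constant and removes the restriction $H<3/4$.

*The method.* The likelihood is an integral over the volatility path, and we do not expand it. Following Gobet [10], we write the score as the conditional expectation of a divergence on Wiener space. We choose the vector field so that a change of parameter is absorbed partly by the volatility and partly by a dilation of the returns. This splitting is in the spirit of Stam's inequality [15].

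The resulting divergence is close to an explicit quadratic form in unobserved noises. The Poincaré inequality then shows that this form is also close to a centred function of the data. Conditioning therefore has a negligible effect, and the score is identified. Only fluctuations have to be estimated, so the increasingly long bias expansions that [6, 7] require as $H\downarrow0$ do not arise.

*Organisation of the paper.* Section 2 states the results and Section 3 discusses them. Section 4 deduces the theorems from two propositions, which are proved in Sections 5 and 6. Three auxiliary lemmas are proved in the appendices.

## 2. The rough volatility model with leverage

### 2.1. Model and main result

Let $B$ and $B^\perp$ be independent two-sided Brownian motions. Put $\bar\rho=(1-\rho^2)^{1/2}$ and $W=\rho B+\bar\rho B^\perp$. In (1) we use the Mandelbrot–Van Ness representation of standard fractional Brownian motion,
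$$
W^H_t=\Gamma_H^{1/2}\int_{\mathbb R}\big(g(t-s)-g(-s)\big)\,dW_s,\qquad
g(t)=\frac{t_+^{H-1/2}}{\Gamma(H+\frac12)},\qquad \Gamma_H=\Gamma(2H+1)\sin(\pi H).
$$
The parameter is
$$\theta=(H,\eta,\rho)\in\Theta=(0,1)\times(0,\infty)\times(-1,1).$$
We observe $Y=(Y_1,\dots,Y_n)$, where $Y_i=\sqrt n\,(S_{i/n}-S_{(i-1)/n})$. The case $\rho=0$ is the general model of [6]. Our estimator is invariant under rescaling of $Y$, and our lower bounds hold with $\sigma_0$ known. We therefore set $\sigma_0=1$.

Write $\nu=1/(2H+1)$ and $\mu=\pi\nu/\sin(\pi\nu)$, and define
$$
J(\theta)=\frac{\mu}{\pi}\Big(\frac{\Gamma_H\eta^2(1-\rho^2)}{2}\Big)^{\nu}
\Big[4H\nu\Big(\mu^2-\frac1{4H^2}\Big)+\frac{\rho^2}{1-\rho^2}\Big(\mu^2+\frac{\pi^2}4\Big)\Big]. \tag{2}
$$
This number is positive by Lemma 2 below. Set
$$
v_n(\theta)=J(\theta)^{-1/2}\,n^{-1/(4H+2)},\qquad w_n(\theta)=\frac{\eta\log n}{2H+1}\,v_n(\theta).
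$$

**Theorem 1.** *Let $\mathcal D\subset\Theta$ be compact with non-empty interior, and let $\mathcal Z$ be standard normal. For every $p>0$,*
$$
\lim_{n\to\infty}\inf_{\widehat H}\sup_{\theta\in\mathcal D}\mathbb E_\theta\Big|\frac{\widehat H-H}{v_n(\theta)}\Big|^p
=\lim_{n\to\infty}\inf_{\widehat\eta}\sup_{\theta\in\mathcal D}\mathbb E_\theta\Big|\frac{\widehat\eta-\eta}{w_n(\theta)}\Big|^p
=\mathbb E|\mathcal Z|^p,
$$
*where the infima run over all estimators. The same holds if $\mathcal D$ is a compact subset of $\Theta\cap\{\rho=0\}$ with non-empty relative interior. The estimator of Section 2.3, which depends on neither $\mathcal D$ nor $p$, attains both limits.*

### 2.2. Local asymptotic normality

For $T>0$, put $\delta=T/n$ and $t_i=i\delta$. We call $I_i=(t_{i-1},t_i]$ a *cell* and write $e_i=\delta^{-1/2}\mathbf 1_{I_i}$, for $i\in\mathbb Z$. Stretch time by the factor $T$, keeping the names of the rescaled processes. The model becomes
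$$
Y_i=\delta^{-1/2}\int_{I_i}\sigma_t\,dB_t,\qquad \sigma_t^2=e^{\sqrt\delta\,G_t},\qquad
G_t=\int_{\mathbb R}\big(g(t-s)-g(-s)\big)(a\,dB_s+b\,dB_s^\perp), \tag{3}
$$
with the new parameter
$$
\vartheta=(H,a,b)=\Phi_{n,T}(\theta),\qquad (a,b)=\eta\,\big(\Gamma_H\,n\,T^{-2H-1}\big)^{1/2}(\rho,\bar\rho). \tag{4}
$$
The map $\Phi_{n,T}$ is a diffeomorphism from $\Theta$ onto $(0,1)\times\mathbb R\times(0,\infty)$. It plays the role of the non-diagonal rate matrices of [3, 17]. We write $\mathcal L_\vartheta$ for the density of $Y$ and $\ell_\vartheta=\nabla_\vartheta\log\mathcal L_\vartheta$ for the score. Their existence is checked in Section 4.1.

For $\lambda\ne0$, using the principal branch, let
$$
\gamma(\lambda)=(i\lambda)^{-H-1/2},\qquad \alpha=a\gamma,\qquad \beta=b\gamma,\qquad \Sigma=2+|\beta|^2.
$$
A dot denotes differentiation in a direction $\dot\vartheta=(\dot H,\dot a,\dot b)$. Define the symmetric matrix $\mathcal I(\vartheta)$ by
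$$
\dot\vartheta^\top\mathcal I(\vartheta)\dot\vartheta=\frac1{4\pi}\int_{\mathbb R}\Big(\frac{\dot\Sigma^2}{\Sigma^2}+\frac{2|\dot\alpha|^2}{\Sigma}\Big)d\lambda. \tag{5}
$$

**Lemma 2.** *The matrix $\mathcal I(\vartheta)$ is positive definite. At $\vartheta=(H,\eta\Gamma_H^{1/2}\rho,\eta\Gamma_H^{1/2}\bar\rho)$, we have $(\mathcal I(\vartheta)^{-1})_{11}=1/J(\theta)$. If $a=0$, the entries linking $a$ to $(H,b)$ vanish.*

Given a sequence $\theta_n^\circ\to\theta_\infty\in\Theta$, its *frame* consists of
$$
T=n^{1/(2H_n^\circ+1)},\qquad \vartheta_n^\circ=\Phi_{n,T}(\theta_n^\circ),\qquad \vartheta_\infty=\lim_n\vartheta_n^\circ,\qquad \mathcal I=\mathcal I(\vartheta_\infty).
$$
By Lemma 2, $(\mathcal I^{-1})_{11}=1/J(\theta_\infty)$.

**Theorem 3.** *In the frame of any such sequence, let $\Delta_n=T^{-1/2}\ell_{\vartheta_n^\circ}(Y)$. Under $\mathbb P_{\theta_n^\circ}$, we have $\Delta_n\Rightarrow\mathcal N(0,\mathcal I)$ and, for every $u\in\mathbb R^3$,*
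$$
\log\frac{\mathcal L_{\vartheta_n^\circ+u/\sqrt T}(Y)}{\mathcal L_{\vartheta_n^\circ}(Y)}=u^\top\Delta_n-\tfrac12u^\top\mathcal Iu+o_{\mathbb P}(1).
$$

### 2.3. Construction of an efficient estimator

All definitions are meant for large $n$. Put $K_n=\log n$ and $\epsilon_n=\exp(-\sqrt{\log n})$. Fix a smooth even function $\chi:\mathbb R\to[0,1]$, equal to $1$ on $[-\frac12,\frac12]$ and supported in $[-1,1]$. The Fourier transform is $\hat f(\lambda)=\int e^{-i\lambda t}f(t)\,dt$, and its inverse is denoted by a check.

*A pilot estimator.* Divide the observations into $\lfloor n/l\rfloor$ blocks of length $l$. Let $V_j$ be the mean of the $Y_i^2$ in block $j$, and set
$$
x_j=(lV_j)^{-1/2}\sum_{i\in\text{block }j}Y_i,\qquad d_j=\log V_j-2\log V_{j-1}+\log V_{j-2}.
$$
Let $\mathsf E(l)$ and $\mathsf C(l)$ be the averages of $d_j^2$ and $x_jd_j$ over $j\ge3$. The function
$$\kappa(H)=\operatorname{Var}\int_0^1(W^H_{t+2}-2W^H_{t+1}+W^H_t)\,dt$$
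is smooth and positive. With $l_n=\lceil n^{2/3}\rceil$, let $\widetilde H$ be $\frac12\log_2(\mathsf E(2l_n)/\mathsf E(l_n))$ truncated to $[K_n^{-1},1-K_n^{-1}]$, and put
$$
\widetilde\eta=\Big(\frac n{l_n}\Big)^{\widetilde H}\Big(\frac{\mathsf E(l_n)}{\kappa(\widetilde H)}\Big)^{1/2},\qquad
\widetilde\rho=\Gamma(\widetilde H+\tfrac52)\,\mathsf C(l_n)\Big(\frac{\kappa(\widetilde H)}{\Gamma_{\widetilde H}\,\mathsf E(l_n)}\Big)^{1/2}.
$$

**Lemma 4.** *Let $\widetilde\theta=(\widetilde H,\widetilde\eta,\widetilde\rho)$. For each compact $\mathcal D\subset\Theta$, there is $c>0$ such that $\sup_{\mathcal D}\mathbb P_\theta(|\widetilde\theta-\theta|>n^{-c})=O(n^{-q})$ for all $q>0$.*

*An approximate score.* Fix $\theta^\circ\in\Theta$ and take $T=n^{1/(2H^\circ+1)}$. Let $\varpi(\lambda)=\chi(\lambda/\log K_n)-\chi(\lambda\log K_n)$. To a function $m$ that is smooth away from $0$ and satisfies $m(-\lambda)=\overline{m(\lambda)}$, associate the real filter
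$$
f_m(t)=\frac{d^2}{dt^2}\Big[\chi(t/K_n)\,\frac1{2\pi}\int_{\mathbb R}e^{i\lambda t}\,\frac{\varpi(\lambda)m(\lambda)}{(i\lambda)^2}\,d\lambda\Big]. \tag{6}
$$
It is supported in $[-K_n,K_n]$ and has two vanishing moments. Let $\mathrm{RV}_t$ be the mean of the $Y_i^2$ over the cells that meet $[t-K_n,t+K_n]$. Define
$$
\mathsf B_t[m]=\sum_i\langle f_m(t-\cdot),e_i\rangle\frac{Y_i}{\sqrt{\mathrm{RV}_t}},\qquad
\mathsf Z_t[m]=\sum_i\langle f_m(t-\cdot),e_i\rangle\frac{Y_i^2}{\mathrm{RV}_t}.
$$
Evaluate $\alpha$, $\Sigma$ and their $\vartheta$-gradients at $\Phi_{n,T}(\theta^\circ)$, and form the $\mathbb R^3$-valued statistic
$$
\Psi_{\theta^\circ}=\int_{K_n+1}^{T-K_n-1}
\Big(\mathsf Z_t\Big[\frac1\Sigma\Big]-\mathsf B_t\Big[\frac\alpha\Sigma\Big]\Big)
\Big(\mathsf Z_t\Big[\frac{\nabla\Sigma}{2\Sigma}\Big]+\mathsf B_t\Big[\nabla\alpha-\frac{\alpha\nabla\Sigma}{2\Sigma}\Big]\Big)dt. \tag{7}
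$$
For fixed $n$, this is a bounded function of $Y$. Hence $\psi_{\theta^\circ}(\theta)=\mathbb E_\theta[\Psi_{\theta^\circ}]$ is a known continuous function of $\theta$.

*The final estimator.* Following Le Cam's discretisation device, let $\theta^\circ$ be a point nearest to $\widetilde\theta$ in the grid
$$\epsilon_n\mathbb Z^3\cap\big([K_n^{-1},1-K_n^{-1}]\times[K_n^{-1},K_n]\times[K_n^{-1}-1,1-K_n^{-1}]\big).$$
Define $\widehat\theta_n=(\widehat H_n,\widehat\eta_n,\widehat\rho_n)$ as a measurable minimiser of
$$
\theta\longmapsto|\Psi_{\theta^\circ}-\psi_{\theta^\circ}(\theta)|\quad\text{over the cube }|\theta-\theta^\circ|_\infty\le\epsilon_n. \tag{8}
$$

**Theorem 5.** *Let $\theta_n\to\theta_\infty\in\Theta$, and use the frame of $(\theta_n)$. Under $\mathbb P_{\theta_n}$,*
$$
\sqrt T\big(\Phi_{n,T}(\widehat\theta_n)-\Phi_{n,T}(\theta_n)\big)=\mathcal I^{-1}\Delta_n+o_{\mathbb P}(1)\Rightarrow\mathcal N(0,\mathcal I^{-1}), \tag{9}
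$$
*and*
$$
\Big(\frac{\widehat H_n-H_n}{v_n(\theta_n)},\frac{\widehat\eta_n-\eta_n}{w_n(\theta_n)}\Big)\Rightarrow(\mathcal Z,\mathcal Z).
$$
*In both statements, all moments converge.*

## 3. Discussion

- **About the information.** Formula (5) is Whittle's formula for the Gaussian experiment in which one observes $B$, together with $G$ in independent white noise of intensity $2$. The number $2$ is the inverse Fisher information for the log-variance of a centred normal variable. It is smaller than $\pi^2/2$, the variance of the noise in the log-squared returns used in [6]. At $\rho=0$, (5) has the form found in [17] for additive white noise.

- **About leverage.** Leverage does not change the rate, but it can change the constant considerably. For $H=0.1$ and fixed $\eta$, the information (2) is about $21$ times larger at $\rho=-0.7$ than at $\rho=0$. By (9), $\widehat\rho_n$ is efficient too, at the rate $n^{-1/(4H+2)}$. As $|\rho|\to1$, $J$ tends to infinity. We do not treat the degenerate case $|\rho|=1$.

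- **Implementation.** Theorem 5 gives $v_n(\widehat\theta_n)/v_n(\theta_n)\to1$ in probability. The Gaussian confidence intervals $\widehat H_n\pm z\,v_n(\widehat\theta_n)$ are therefore asymptotically valid, uniformly on compact sets. The function $\psi_{\theta^\circ}$ is not given in closed form and would be evaluated by simulation, as in indirect inference [11]. The cut-offs were chosen to simplify the proofs, and we make no finite-sample claim.

- **Model choice.** Our results concern the parametric model (1). The estimators of [7] apply to semiparametric models that are not covered here.

## 4. Proof of Theorems 1, 3 and 5

### 4.1. Preparations for the proof

Fix a sequence $(\theta_n^\circ)$ and its frame. Let $\mathcal B_n$ be the ball with centre $\vartheta_n^\circ$ and radius $\sqrt{\epsilon_n}$. For large $n$, it contains the image of the cube (8), on which $\Phi_{n,T}$ is $O(\log n)$-Lipschitz. Estimates are uniform in $\vartheta\in\mathcal B_n$. On this ball, $\delta\sim T^{-2H}$.

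We realise (3) for all $\vartheta$ with the same pair $(B,B^\perp)$, so that $Y$ depends on $\vartheta$. We write $\|\cdot\|_p$ for the norm of $L^p(\Omega)$, with $p\ge2$ arbitrary.

*The density.* Given $W$, the $Y_i$ are independent and Gaussian, with means $\rho\delta^{-1/2}\int_{I_i}\sigma\,dW$ and variances $\bar\rho^2\delta^{-1}\int_{I_i}\sigma^2dt$. With $W$ held fixed, the means, variances and inverse variances are $C^1$ functions of $\vartheta$ with values in every $L^p(\Omega)$. Averaging the conditional density shows that $\mathcal L_\vartheta(y)$ is positive and $C^1$ in $\vartheta$, with a gradient that is locally bounded in $(\vartheta,y)$.

The same conditioning controls negative moments. Let $\mathrm{RV}$ be the mean of the $Y_i^2$ over $k\ge4p$ consecutive cells, whose union is $(\tau,\tau']$. Given $W$, it stochastically dominates $\bar\rho^2\inf_{[\tau,\tau']}\sigma^2$ times $k^{-1}$ times a chi-square variable with $k$ degrees of freedom. Hence
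$$
\|\sigma_\tau^2/\mathrm{RV}\|_p\le C_p\,\bar\rho^{-2}\Big\|\sup_{\tau\le t\le\tau'}\sigma_\tau^2/\sigma_t^2\Big\|_p. \tag{10}
$$
We use this together with the fact that $\sup_{[0,1]}|W^H|$ has all exponential moments, locally uniformly in $H$.

*Malliavin calculus.* Let $D$ be the derivative with respect to $(B,B^\perp)$, with values in $\mathfrak H=L^2(\mathbb R;\mathbb R^2)$. Let $D^*$ be its adjoint and $\|\cdot\|_{1,p}$ the Sobolev norm. We use the following standard facts; see [13, Chapter 1].

- **(M1)** $\mathbb E(D^*u)^2\le\mathbb E\|u\|_{\mathfrak H}^2+\mathbb E\|Du\|^2_{\mathfrak H\otimes\mathfrak H}$. For deterministic $h$, $D^*h$ is the Wiener integral of $h$, and $D^*(Fh)=F\,D^*h-\langle DF,h\rangle$.
- **(M2)** On a fixed finite sum of Wiener chaoses, scalar or Hilbert-valued, $\|F\|_{1,p}\le C_p\|F\|_2$.
- **(M3)** $\|F-\mathbb EF\|_p\le C_p\big\|\,\|DF\|_{\mathfrak H}\big\|_p$.
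- **(M4)** For adapted $x$, $D_s\int_Ix_t\,dB_t=(x_s\mathbf 1_I(s),0)+\int_ID_sx_t\,dB_t$. By Burkholder's inequality, $\|\int_Ix_t\,dB_t\|_{1,p}^2\le C_p\int_I\|x_t\|_{1,p}^2dt$.

*A third noise and its quadratic forms.* Put $\xi_i=B(e_i)$ and
$$
N(f)=2^{-1/2}\sum_{i\in\mathbb Z}\langle f,e_i\rangle(\xi_i^2-1).
$$
For a row vector $f=(f_1,f_2,f_3)$ of $L^2$ functions, let $\Xi(f)=B(f_1)+B^\perp(f_2)+N(f_3)$. Then $\|\Xi(f)\|_2\le\|f\|_{L^2}$.

A *symbol* is a matrix-valued function satisfying $P(-\lambda)=\overline{P(\lambda)}$. Its conjugate transpose is $P^*$, and $|P|$ is its Frobenius norm. For a row symbol $\mathbf p\in L^2$, put $\Xi_t[\mathbf p]=\Xi(\check{\mathbf p}(t-\cdot))$. The spectral form of (3) is $G_t=\Xi_0[(e^{i\lambda t}-1)(\alpha,\beta,0)]$. Equivalently, for $f\in L^2(\mathbb R)$,
$$
\mathcal Kf(t):=\int\big(g(t-s)-g(-s)\big)f(s)\,ds=\frac1{2\pi}\int(e^{i\lambda t}-1)\gamma(\lambda)\hat f(\lambda)\,d\lambda. \tag{11}
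$$

For a $3\times3$ kernel $A(t,s)=f(t)^\top h(s)$, put $Q(A)=\Xi(f)\Xi(h)-\mathbb E[\Xi(f)\Xi(h)]$, and extend by linearity. For a $3\times3$ symbol $P\in L^2$, write
$$Q_T(P)=Q\big(\mathbf 1_{[0,T]}(t)\check P(t-s)\big).$$

**Lemma 6.**

1. *The map $Q$ extends to all $L^2$ kernels, with $\|Q(A)\|_p\le C_p\|A\|_{L^2}$. In particular, $\|Q_T(P)\|_p\le C_p\sqrt T\|P\|_{L^2}$.*
2. *If $P$ is fixed and $P^*=-P$, then $\|Q_T(P)\|_2=o(\sqrt T)$.*
3. *For fixed $P$, we have $T^{-1/2}Q_T(P)\Rightarrow\mathcal N\big(0,\frac1{4\pi}\int|P+P^*|^2\big)$, and the variances converge.*

Let $\mathbf e_1,\mathbf e_2,\mathbf e_3$ be the coordinate rows. Put $\mathbf r=(0,\beta,\sqrt2)$ and $\mathbf z=\alpha\mathbf e_1+\mathbf r$, so that $\mathbf r\mathbf r^*=\Sigma$. For a direction $\dot\vartheta$, define
$$
P_\vartheta=\frac{\mathbf r^*}{\Sigma}\Big(\dot\alpha\,\mathbf e_1+\frac{\dot\Sigma}{2\Sigma}\,\mathbf r\Big).
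$$
We have
$$
|P_\vartheta|\le C|\dot{\mathbf z}|\,\Sigma^{-1/2}\le C\big(1+\big|\log|\lambda|\big|\big)(1+|\lambda|)^{-H-1/2}, \tag{12}
$$
so $\vartheta\mapsto P_\vartheta$ is continuous in $L^2$. Define the random vector $\mathcal Q$ by $\dot\vartheta^\top\mathcal Q=Q_T(P_{\vartheta_\infty})$. Since $|P_\vartheta+P_\vartheta^*|^2=\dot\Sigma^2/\Sigma^2+2|\dot\alpha|^2/\Sigma$, Lemma 6 gives
$$
T^{-1/2}\mathcal Q\Rightarrow\mathcal N(0,\mathcal I),\qquad T^{-1}\mathbb E[\mathcal Q\mathcal Q^\top]\to\mathcal I,\qquad\|\mathcal Q\|_p=O(\sqrt T). \tag{13}
$$

### 4.2. Outline and completion of the proofs

Write $\Psi=\Psi_{\theta_n^\circ}$, and let $\psi(\vartheta)$ be its mean. The theorems rest on two approximations.

**Proposition 7.** *The score is centred, and $\sup_{\vartheta\in\mathcal B_n}\|\ell_\vartheta(Y)-\mathbb E[\mathcal Q\mid Y]\|_2=o(\sqrt T)$.*

**Proposition 8.** *For every $p\ge2$, $\sup_{\vartheta\in\mathcal B_n}\|\Psi-\psi(\vartheta)-\mathcal Q\|_p=o(\sqrt T)$.*

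Since $\Psi$ is a function of $Y$, conditioning the second estimate on $Y$ gives
$$
\ell_\vartheta(Y)=\Psi-\psi(\vartheta)+o_{L^2}(\sqrt T)=\mathcal Q+o_{L^2}(\sqrt T). \tag{14}
$$
Thus $\mathbb E[\Psi\ell_\vartheta(Y)^\top]=T(\mathcal I+o(1))$. Integrating along a segment and using Fubini's theorem, we get
$$
\psi(\vartheta')-\psi(\vartheta)=T(\mathcal I+o(1))(\vartheta'-\vartheta),\qquad\text{uniformly for }\vartheta,\vartheta'\in\mathcal B_n. \tag{15}
$$

*Proof of Theorem 3.* The convergence of $\Delta_n$ follows from (13) and (14). For $0\le s\le1$, let $\mathcal L_s$ be the density at $\vartheta_n^\circ+su/\sqrt T$. Put $\Delta=T^{-1/2}u^\top(\Psi-\psi(\vartheta_n^\circ))$ and $\iota=u^\top\mathcal Iu$. By (14) and (15),
$$
\sup_{0\le s\le1}\int(\partial_s\log\mathcal L_s-\Delta+s\iota)^2\mathcal L_s\,dy\to0.
$$
The function $q_s=\mathcal L_s^{1/2}\exp(-s\Delta/2+s^2\iota/4)$ satisfies $\partial_sq_s=\frac12q_s(\partial_s\log\mathcal L_s-\Delta+s\iota)$. Hence $\int_{\{|\Delta|\le R\}}(q_1-q_0)^2dy\to0$ for each $R$. Since $\Delta$ is tight under $\mathcal L_0=q_0^2$, it follows that $q_1/q_0\to1$ in probability. This is the claimed expansion, because $\Delta=u^\top\Delta_n+o_{\mathbb P}(1)$. ∎

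*Proof of Theorem 5.* By Lemma 4, outside an event of probability $O(n^{-q})$ for every $q$, the point $\theta^\circ$ is one of the at most eight grid points within sup-distance $3\epsilon_n/4$ of $\theta_n$. First fix a deterministic sequence of such grid points and work in its frame. Let $\vartheta_n$ and $\widehat\vartheta$ be the images of $\theta_n$ and of the minimiser in (8).

Put $x=(\Psi-\psi(\vartheta_n))/T$. By Proposition 8 and (13), $\|x\|_p=O(T^{-1/2})$. Since $\theta_n$ lies in the cube, $|\psi(\widehat\vartheta)-\psi(\vartheta_n)|\le2T|x|$. Then (15) gives
$$|\widehat\vartheta-\vartheta_n|\le C|x|. \tag{16}$$
The preimage of $\vartheta_n+\mathcal I^{-1}x$ is at distance $O_{\mathbb P}(T^{-1/2}\log n)=o_{\mathbb P}(\epsilon_n)$ from $\theta_n$. It therefore lies in the cube with probability tending to one. By (15), the criterion at this point is $o(T|x|)$, and so is the minimum. Applying (15) again, and then (14), we find
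$$
\sqrt T(\widehat\vartheta-\vartheta_n)=\mathcal I^{-1}T^{-1/2}\ell_{\vartheta_n}(Y)+o_{\mathbb P}(1). \tag{17}
$$

Now let $T'$ be the horizon in the frame of $(\theta_n)$. Since $\epsilon_n\log n\to0$, we have $T/T'\to1$. The change of frame multiplies $(a,b)$ by $(T/T')^{H+1/2}$, so its Jacobian tends to the identity locally uniformly. Hence (17) and the moment bound from (16) hold in the frame of $(\theta_n)$, for each of the at most eight choices. This proves (9). On the exceptional event, the normalised errors are bounded by a fixed power of $n$, so all moments converge.

Finally, (4) gives
$$
\log\eta=\tfrac12\log\frac{a^2+b^2}{n\Gamma_H}+(H+\tfrac12)\log T. \tag{18}
$$
Outside the exceptional event, $|\widehat\theta_n-\theta_n|=O(\epsilon_n)$. Therefore
$$\widehat\eta_n-\eta_n=\eta_n(\widehat H_n-H_n)\log T+o_{L^p}(T^{-1/2}\log T).$$
Lemma 2 completes the proof. ∎

*Proof of Theorem 1.* For the upper bounds, choose $\theta_n\in\mathcal D$ that nearly maximise the risk of $\widehat\theta_n$, and apply Theorem 5 along convergent subsequences.

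For the lower bounds, use the frame of a constant sequence equal to an interior point $\theta$ of $\mathcal D$. Let $\theta_{n,u}=\Phi_{n,T}^{-1}(\vartheta_\infty+u/\sqrt T)$. For fixed $u$, this point eventually lies in $\mathcal D$. The ratios $v_n(\theta_{n,u})/v_n(\theta)$ and $w_n(\theta_{n,u})/w_n(\theta)$ tend to $1$, and by (18),
$$
\frac{H_{n,u}-H}{v_n(\theta)}=J(\theta)^{1/2}u_1,\qquad\frac{\eta_{n,u}-\eta}{w_n(\theta)}\to J(\theta)^{1/2}u_1.
$$
We apply the Hájek–Le Cam theorem [18, Theorem 3.11.5]. It states that under LAN, the local asymptotic minimax risk for a linear functional $c^\top u$ and a symmetric subconvex loss is at least the expected loss of $\mathcal N(0,c^\top\mathcal I^{-1}c)$. Here the variance is $1$ by Lemma 2. Use the loss $|x|^p\wedge R$ and let $R\to\infty$.

If $\mathcal D\subset\{\rho=0\}$, restrict to $u_2=0$. The last assertion of Lemma 2 shows that the variance is unchanged. ∎

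## 5. Proof of Proposition 7

### 5.1. Construction of a vector field

Fix a unit direction $\dot\vartheta$. We look for a field on Wiener space that moves each $Y_i$ at the speed
$$\dot Y_i=\tfrac12\int_{I_i}\sigma_t\dot G_t\,dB_t,$$
and whose divergence is close to $\dot\vartheta^\top\mathcal Q$. Define the symbol
$$
M=\frac{\mathbf r^*\dot{\mathbf z}-\dot{\mathbf r}^*\mathbf r}{\Sigma}+\frac{\beta\overline{\dot\beta}}{\Sigma^2}\,\mathbf r^*\mathbf r.
$$
It satisfies the bound (12), its first row is zero, and $\mathbf rM=\dot{\mathbf z}$. In terms of its other two rows,
$$
\beta M_2+\sqrt2M_3=\dot{\mathbf z}. \tag{19}
$$
Since $\dot\Sigma=2\operatorname{Re}(\beta\overline{\dot\beta})$, the difference
$$
M-P_\vartheta=\frac{\mathbf r^*\dot{\mathbf r}-\dot{\mathbf r}^*\mathbf r}{\Sigma}+\frac{i\operatorname{Im}(\beta\overline{\dot\beta})}{\Sigma^2}\,\mathbf r^*\mathbf r
$$
is skew-Hermitian. Lemma 6 and the $L^2$-continuity of $M$ in $\vartheta$ give
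$$
\|Q_T(M)-\dot\vartheta^\top\mathcal Q\|_2=o(\sqrt T). \tag{20}
$$

Fix $\Lambda\ge1$, and let $\phi$ be the even Schwartz function with $\hat\phi(\lambda)=\chi(\lambda/\Lambda)$. Put
$$d(\Lambda)=\sup_\vartheta\big(\|(1-\hat\phi)\dot{\mathbf z}\|_{L^2}+\|(1-\hat\phi)M\|_{L^2}\big),$$
where the supremum is over a fixed compact neighbourhood of $\vartheta_\infty$. Then $d(\Lambda)\to0$ as $\Lambda\to\infty$. In this section, $O(\cdot)$ and $o(\cdot)$ may depend on $\Lambda$, but constants written $C$ do not.

Define the smooth processes
$$
c_t=\sqrt2\,\Xi_t[\hat\phi M_3],\qquad F_t=(\phi*\dot G)_t-c_t.
$$
By (19), the time derivative of $F$ is $F'_t=b\,\Xi_t[(i\lambda)^{1/2-H}\hat\phi M_2]$. The variables $c_t$, $c'_t$, $F'_t$ and $F_0$ are $O(1)$ in every norm $\|\cdot\|_{1,p}$, uniformly in $t$.

Let $\bar c_i$ be the average of $c$ over $I_i$, and let $\partial^{H-1/2}$ be the Fourier multiplier $(i\lambda)^{H-1/2}$. Our field is
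$$
u=\Big(\zeta,\ h-\frac ab\,\phi*\zeta\Big),\qquad
\zeta=\frac12\sum_{i=1}^n\bar c_i\xi_i\mathbf 1_{I_i},\qquad
h=\frac1b\,\partial^{H-1/2}\big(F'\mathbf 1_{[0,T]}+F_0\mathbf 1_{[0,1]}\big).
$$
The component $\zeta$ dilates the increments of $B$, and $h$ shifts the volatility. The term $\phi*\zeta$ cancels the low-frequency effect of the dilation on the volatility.

### 5.2. The divergence of the field

**Lemma 9.** *The field $u$ is in the domain of $D^*$, and $\|D^*u-Q_T(\hat\phi M)\|_2=o(\sqrt T)$. Moreover, for deterministic $x$,*
$$
\|\langle x,\zeta\rangle\|_{1,p}=O(\sqrt\delta)\big(\|x\|_{L^1[0,T]}+\|x\|_{L^2[0,T]}\big). \tag{21}
$$

*Proof.* Since $\hat\phi M_3\in L^1\cap L^2$, we have $\bar c_i=\Xi(f^i)$ with $f^i$ bounded in $L^2\cap L^\infty$. In particular, $\langle f^i_j,e_i\rangle=O(\sqrt\delta)$ for each component $j$.

Put $x_i=\int_{I_i}x$. The variable $2\langle x,\zeta\rangle=\sum_ix_i\xi_i\bar c_i$ has mean $\sum_ix_i\langle f_1^i,e_i\rangle=O(\sqrt\delta)\|x\|_{L^1[0,T]}$. Its centred part is $Q$ applied to a kernel of squared norm $O(\sum_ix_i^2)=O(\delta)\|x\|^2_{L^2[0,T]}$. With Lemma 6 and (M2), this proves (21).

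*The term $\phi*\zeta$.* Take $x=\phi(t-\cdot)$ in (21), square, and integrate in $t$. This gives $\mathbb E\|\phi*\zeta\|_{L^2}^2=O(\delta T)$. By (M1) and (M2), the divergence of this term is $o_{L^2}(\sqrt T)$.

*The term $\zeta$.* By (M1),
$$
D^*(\zeta,0)=\frac{\sqrt\delta}2\sum_{i=1}^n\bar c_i(\xi_i^2-1)-\frac{\sqrt\delta}2\sum_{i=1}^n\big(\xi_i\langle f_1^i,e_i\rangle+\sqrt2\,\xi_i^2\langle f_3^i,e_i\rangle\big).
$$
The left side is centred. After centring, the first term on the right is exactly $Q_T(\hat\phi\,\mathbf e_3^*M_3)$. The second has variance $O(n\delta^2)=o(T)$.

*The term $h$.* Suppose that $h_t=\Xi(A(t,\cdot))$ for a row kernel $A\in L^2$. Then $D^*(0,h)=Q(\mathbf e_2^\top A)$. For rank-one kernels this follows from (M1), because $B$ and $N$ do not depend on $B^\perp$. It extends to all kernels by continuity.

The function $\partial^{H-1/2}\mathbf 1_{[0,1]}$ is in $L^2$, so the term with $F_0$ contributes $O(1)$ to $\|A\|_{L^2}$. We compare the rest of $A$ with the kernel $\mathbf 1_{[0,T]}(t)(\hat\phi M_2)^\vee(t-s)$. By Plancherel's theorem, their squared distance is a constant times
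$$
\iint|\hat{\mathbf 1}_{[0,T]}(\lambda-\lambda')|^2\,\Big|\frac{(i\lambda)^{H-1/2}}{(i\lambda')^{H-1/2}}-1\Big|^2\,|\hat\phi M_2|^2(\lambda')\,d\lambda\,d\lambda'.
$$
Use $|\hat{\mathbf 1}_{[0,T]}(x)|^2\le\min(T^2,4x^{-2})\le4T^{1-H}|x|^{-1-H}$, and substitute $\lambda=\lambda'y$. The integral in $y$ converges. Indeed, its integrand is $O(1+|y|^{2H-1})$ near $0$, bounded near $1$, and $O(|y|^{-1-H}+|y|^{H-2})$ at infinity. The squared distance is therefore at most
$$CT^{1-H}\int|\lambda'|^{-H}|\hat\phi M_2|^2(\lambda')\,d\lambda'=O(T^{1-H}),$$
by (12). Hence $A\in L^2$ and $D^*(0,h)=Q_T(\hat\phi\,\mathbf e_2^*M_2)+o_{L^2}(\sqrt T)$. Adding the three terms proves the lemma. ∎

### 5.3. The action of the field on the observations

Put $r_i=\dot Y_i-\langle DY_i,u\rangle$ and $\bar\sigma_i=\delta^{-1}\int_{I_i}\sigma_t\,dt$.

**Lemma 10.** *Uniformly in $1\le i\le n$,*
$$\|r_i/\bar\sigma_i\|_{1,2}\le\sqrt\delta\,\big(Cd(\Lambda)+o(1)+O(1)\mathbf 1_{\{t_{i-1}<1\}}\big).$$

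*Proof. The shift of the volatility.* Let $k=g-g*\phi$. We claim that
$$
\|k\|_{L^1}+\|k\|_{L^2}=O(1),\qquad\|k(\cdot+\delta)-k\|_{L^1}=O(\sqrt\delta). \tag{22}
$$
Split $g$ into $g_0=\chi g$ and $g_1=(1-\chi)g$. Direct integration gives these bounds for $g_0$, and hence for $g_0*\phi$. The function $g_1$ is smooth, with $g_1'',g_1'''\in L^1\cap L^2$. Since $\phi$ is even and has integral $1$, Taylor's formula shows that $g_1-g_1*\phi$ and its derivative are in $L^1\cap L^2$. This proves (22).

The field $u=(u^1,u^2)$ shifts $G$ by $X=\mathcal K(au^1+bu^2)$. By (11), $\mathcal K\partial^{H-1/2}f(t)=\int_0^tf$. Thus, for $0\le t\le T$,
$$
X_t=F_t-F_0(1-t)_++a\big((k*\zeta)(t)-(k*\zeta)(0)\big).
$$
Fix $i$ and put $\tau=t_{i-1}$. We have $\dot G_\tau-F_\tau-c_\tau=\Xi_\tau[(1-\hat\phi)\dot{\mathbf z}]$ and $\|c_\tau-\bar c_i\|_{1,p}=O(\delta)$. Together with (21) and (22), this gives
$$
\|\dot G_\tau-X_\tau-\bar c_i\|_{1,p}\le Cd(\Lambda)+O(\sqrt\delta)+O(1)\mathbf 1_{\{\tau<1\}}. \tag{23}
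$$
Also, $(k*\zeta)'(t)=\frac12\sum_j\bar c_j\xi_j\big(k(t-t_{j-1})-k(t-t_j)\big)$ almost everywhere. Consequently,
$$
\int_{I_i}\|X'_t\|_{1,p}\,dt\le O(\delta)+O(1)\|k(\cdot+\delta)-k\|_{L^1}=O(\sqrt\delta). \tag{24}
$$

*The shift of a return.* For $t\in I_i$, let $R_t=\int_\tau^t(\sigma_s/\sigma_\tau)\,dB_s$. For a deterministic field whose associated $X$ is absolutely continuous, (M4) and integration by parts give
$$
\langle DY_i,u\rangle=\delta^{-1/2}\int_{I_i}\sigma_tu^1_t\,dt+\frac{\sigma_\tau}2\Big(X_\tau R_{t_i}+\int_{I_i}(R_{t_i}-R_t)X'_t\,dt\Big).
$$
Both sides are almost surely continuous for the separable norm $\|u\|_{\mathfrak H}+\|X'\|_{L^1[0,T]}$. The identity therefore holds simultaneously for all such fields, and so for our random field. It yields
$$
\begin{aligned}
\frac{2r_i}{\sigma_\tau}={}&(\dot G_\tau-X_\tau-\bar c_i)R_{t_i}+\int_{I_i}(\dot G_t-\dot G_\tau)\,dR_t\\
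&-\int_{I_i}(R_{t_i}-R_t)X'_t\,dt+\bar c_i\Big(R_{t_i}-\sqrt\delta\,\xi_i\frac{\bar\sigma_i}{\sigma_\tau}\Big).
\end{aligned} \tag{25}
$$

For $t\in I_i$, Gaussian moment bounds and (M4) give
$$
\|\sigma_t/\sigma_\tau-1\|_{1,p}\le C\delta^{1/2+H},\qquad
\|\dot G_t-\dot G_\tau\|_{1,p}\le C\delta^H|\log\delta|,\qquad
\|R_t\|_{1,p}\le C\sqrt\delta.
$$
Jensen's inequality bounds the moments of $\sigma_\tau/\bar\sigma_i$, and the chain rule then gives $\|\sigma_\tau/\bar\sigma_i\|_{1,p}\le C$.

The first term of (25) is controlled by (23) and Hölder's inequality. The second is an Itô integral with an adapted integrand, of norm $O(\delta^{1/2+H}|\log\delta|)$. The third is $O(\delta)$ by (24), and the fourth is $O(\delta^{1+H})$. Multiplying by $\sigma_\tau/\bar\sigma_i$ proves the lemma. ∎

### 5.4. Completion of the proof

The directions $o_i=(e_i,-\frac abe_i)$ are mutually orthogonal and leave $G$ unchanged. Thus $\langle DY_j,o_i\rangle=\bar\sigma_i\mathbf 1_{\{i=j\}}$. The correction $\widetilde u=\sum_{i=1}^n(r_i/\bar\sigma_i)o_i$ therefore gives the exact identity
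$$\langle DY_i,u+\widetilde u\rangle=\dot Y_i,\qquad1\le i\le n.$$
By (M1) and Lemma 10, $\|D^*\widetilde u\|_2\le(Cd(\Lambda)+o(1))\sqrt T$. For $\varphi\in C_c^\infty(\mathbb R^n)$, duality gives
$$
\int\varphi\,\dot{\mathcal L}_\vartheta\,dy=\mathbb E[\nabla\varphi(Y)\cdot\dot Y]=\mathbb E[\varphi(Y)D^*(u+\widetilde u)].
$$
Hence $\dot\vartheta^\top\ell_\vartheta(Y)=\mathbb E[D^*(u+\widetilde u)\mid Y]$, which is centred. Lemmas 6 and 9, together with (20), now show that
$$
\limsup_{n\to\infty}\ \sup_{\vartheta\in\mathcal B_n}T^{-1/2}\big\|\dot\vartheta^\top\big(\ell_\vartheta(Y)-\mathbb E[\mathcal Q\mid Y]\big)\big\|_2\le Cd(\Lambda).
$$
The left side does not depend on $\Lambda$. Letting $\Lambda\to\infty$ finishes the proof. ∎

## 6. Proof of Proposition 8

In this section, $\lesssim$ means an inequality up to a constant times a power of $\log n$.

### 6.1. The filters

Let $m$ be one of the scalar symbols in (7). The function $\varpi m/\lambda^2$ is supported in $\{(2\log K_n)^{-1}\le|\lambda|\le\log K_n\}$. Each of its derivatives is bounded by a power of $\log K_n$. The same is therefore true of each Schwartz seminorm of its inverse Fourier transform.

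It follows that the cut-off $\chi(\cdot/K_n)$ in (6) changes this inverse transform, and its first four derivatives, by $O(K_n^{-1})$ in $L^1$. Hence
$$
|\hat f_m(\lambda)-\varpi(\lambda)m(\lambda)|\le CK_n^{-1}\min(\lambda^2,\lambda^{-2}),\qquad\|f_m\|_{C^1}\lesssim1. \tag{26}
$$
The two vanishing moments of $f_m$ also give
$$|(f_m*g)(x)|\lesssim(1+|x|)^{H-5/2}. \tag{27}$$

### 6.2. A local approximation

Fix $t\in[K_n+1,T-K_n-1]$. We call the union of the cells that meet $[t-K_n,t+K_n]$ the *window*, and we denote its left endpoint by $\tau$. To measure dependence on the distant past, put
$$
\omega_t(s)=(1+|t-s|)^{1-H^2},\qquad
[F]_{t,p}=\|F\|_p+\Big\|\Big(\int|D_sF|^2\omega_t(s)\,ds\Big)^{1/2}\Big\|_p.
$$
Write $F=\mathcal O(x)$ if $[F]_{t,p}\lesssim x$ for every $p$, uniformly in $t$. We use three rules.

First, $\mathcal O(x)\mathcal O(y)=\mathcal O(xy)$, by Hölder's inequality.

Second, for an adapted integrand on an interval $I$ within the window,
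$$\Big[\int_Ix_s\,dB_s\Big]_{t,p}^2\lesssim\int_I[x_s]_{t,p}^2\,ds. \tag{28}$$
This follows as in (M4), using Burkholder's inequality in $L^2(\omega_t)$ and the bound $\omega_t\lesssim1$ on the window.

Third, for $s,s'$ in the window,
$$G_s-G_{s'}=\mathcal O(|s-s'|^H),\qquad\sigma_s/\sigma_{s'}=1+\mathcal O(\sqrt\delta\,|s-s'|^H). \tag{29}$$
To see this, consider $\int|g(s-x)-g(s'-x)|^2\omega_t(x)\,dx$. The region $|x-t|\le4K_n$ contributes $\lesssim|s-s'|^{2H}$. The rest contributes at most $C|s-s'|^2\int_1^\infty y^{2H-3}y^{1-H^2}dy$. This last integral is finite, because its exponent is $-1-(1-H)^2$. The estimate for $\sigma$ follows by exponentiation, since $\sqrt\delta K_n\to0$.

**Lemma 11.** *For each filter $f=f_m$ in (7),*
$$
\mathsf B_t[m]=\Xi_t[\hat f\mathbf e_1]+\mathcal O(\delta^{H/2}),\qquad
\mathsf Z_t[m]=\Xi_t[\hat f\mathbf z]+\mathcal O(\delta^{H/2}),
$$
*and both leading terms are $\mathcal O(1)$. Here $\mathbf z$ is evaluated at the true parameter $\vartheta$.*

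*Proof.* Put $f_i=\langle f(t-\cdot),e_i\rangle$ and $\varsigma_i=\sigma_{t_{i-1}}/\sigma_\tau$. The window contains $\lesssim\delta^{-1}$ cells. We have $|f_i|\lesssim\sqrt\delta$ and $\sum_if_i=0$.

By (28) and (29), $Y_i/\sigma_\tau=\varsigma_i\xi_i+\mathcal O(\delta^{1/2+H})$. Expanding $\varsigma_i^2$ to first order, we obtain
$$
\frac{Y_i^2}{\sigma_\tau^2}-1=(\xi_i^2-1)+\sqrt\delta\,(G_{t_{i-1}}-G_\tau)+(\varsigma_i^2-1)(\xi_i^2-1)+\mathcal O(\delta^{1/2+H}+\delta). \tag{30}
$$
Recall that $\xi_i^2-1=2\delta^{-1}\int_{I_i}(B_s-B_{t_{i-1}})\,dB_s$, and that $\varsigma_i=1+\mathcal O(\sqrt\delta)$ is known at time $t_{i-1}$. Thus (28) gives
$$
\sum_if_i(\varsigma_i-1)\xi_i=\mathcal O(\sqrt\delta),\qquad\sum_if_i(\varsigma_i^2-1)(\xi_i^2-1)=\mathcal O(\sqrt\delta).
$$
We sum the other errors by the triangle inequality. Since $\min(H,\frac12)\ge H/2$, this yields
$$
\begin{aligned}
\sigma_\tau^{-1}\sum_if_iY_i&=B(f(t-\cdot))+\mathcal O(\delta^{H/2}),\\
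\sigma_\tau^{-2}\sum_if_iY_i^2&=\int f(t-s)(G_s-G_\tau)\,ds+\sqrt2\,N(f(t-\cdot))+\mathcal O(\delta^{H/2}).
\end{aligned}
$$
The leading terms are $\mathcal O(1)$ by (28) and (29). Since $\int f=0$, they equal $\Xi_t[\hat f\mathbf e_1]$ and $\Xi_t[\hat f\mathbf z]$.

Averaging (30) over the window gives $\mathrm{RV}_t/\sigma_\tau^2=1+\mathcal O(\sqrt\delta)$. By (10), this ratio has bounded negative moments of every fixed order. The chain rule then shows that its inverse and its inverse square root are also $1+\mathcal O(\sqrt\delta)$. This proves the lemma. ∎

### 6.3. Completion of the proof

Fix a direction $\dot\vartheta$. By Lemma 11, the integrand of $\dot\vartheta^\top\Psi$ equals
$$\Xi_t[\mathbf p]\,\Xi_t[\mathbf q]+E_t,\qquad E_t=\mathcal O(\delta^{H/2}),$$
for two deterministic row symbols $\mathbf p$ and $\mathbf q$. By (26) and $|\vartheta-\vartheta_n^\circ|\le\sqrt{\epsilon_n}$, they satisfy
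$$
\mathbf p=\varpi\frac{\mathbf r}\Sigma+O(K_n^{-1}),\qquad
\mathbf q=\varpi\Big(\dot\alpha\,\mathbf e_1+\frac{\dot\Sigma}{2\Sigma}\mathbf r\Big)+O(K_n^{-1})\qquad\text{in }L^2\cap L^\infty.
$$
The leading terms are bounded by powers of $\log K_n$. Moreover, $\varpi\to1$ boundedly away from $\lambda=0$. Hence
$$\|\mathbf p^*\mathbf q-P_{\vartheta_\infty}\|_{L^2}\to0. \tag{31}$$

*The error term.* Let $\mathcal E=\int E_t\,dt$, over the range in (7). We have $\sup_s\int_0^T\omega_t(s)^{-1}dt\le CT^{H^2}$. The Cauchy–Schwarz inequality in $t$ therefore gives
$$
\|D\mathcal E\|_{\mathfrak H}^2\le CT^{H^2}\iint|D_sE_t|^2\omega_t(s)\,ds\,dt.
$$
By (M3), Minkowski's inequality and $\delta\sim T^{-2H}$,
$$
\|\mathcal E-\mathbb E\mathcal E\|_p^2\lesssim T^{1+H^2}\delta^H\lesssim T^{1-H^2}.
$$
Since $T\ge n^{1/3}$, the left side is $o(T)$.

*The main term.* Extending the integral of $\Xi_t[\mathbf p]\Xi_t[\mathbf q]$ to $[0,T]$ changes it by $\lesssim1$ in $L^p$. After centring, the extended integral is $Q(A)$, where
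$$A(r,s)=\int_0^T\check{\mathbf p}(t-r)^\top\check{\mathbf q}(t-s)\,dt.$$
The kernel of $Q_T(\mathbf p^*\mathbf q)$ is given by the same formula, with the restriction $t\in[0,T]$ replaced by $r\in[0,T]$. By Plancherel's theorem in $s$, the squared $L^2$ distance between these kernels is at most
$$
\|\mathbf q\|_{L^\infty}^2\iint|\mathbf 1_{[0,T]}(t)-\mathbf 1_{[0,T]}(r)|\,|\check{\mathbf p}(t-r)|^2\,dt\,dr
\le2\|\mathbf q\|_{L^\infty}^2\int|x|\,|\check{\mathbf p}(x)|^2dx\lesssim1.
$$
The last step uses (27), since the components of $\check{\mathbf p}$ are linear combinations of functions $f_m$ and $f_m*g$. Lemma 6 and (31) now give $\|Q(A)-\dot\vartheta^\top\mathcal Q\|_p=o(\sqrt T)$. ∎

## Appendix A. Quadratic forms: proof of Lemma 6

*Part 1.* Complete $(e_i)_{i\in\mathbb Z}$ to an orthonormal basis $(e_j)$ of $L^2(\mathbb R)$. The row vectors $\mathbf x_j=(B(e_j),B^\perp(e_j),N(e_j))$ are independent and centred, with bounded fourth moments. If $A_{jk}$ are the matrix coefficients of $A$ in this basis, then
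$$Q(A)=\sum_{j,k}\big(\mathbf x_jA_{jk}\mathbf x_k^\top-\mathbb E[\mathbf x_jA_{jk}\mathbf x_k^\top]\big).$$
Terms with different unordered pairs $\{j,k\}$ are orthogonal. This proves the bound for $p=2$, and (M2) gives the general case.

*Part 2.* Put $A^\dagger(t,s)=A(s,t)^\top$, so that $Q(A^\dagger)=Q(A)$. Let $A$ be the kernel of $Q_T(P)$. The squared distance from $A^\dagger$ to the kernel of $Q_T(P^*)$ is
$$2\int\min(|x|,T)\,|\check P(x)|^2dx=o(T). \tag{32}$$
Thus $Q_T(P)=Q_T(P^*)+o_{L^2}(\sqrt T)$, which proves the claim.

*Part 3.* By Part 1 and density, we may assume that $\check P\in C_c^\infty$. Replacing $A$ by its averages on the products of cells costs $O(\delta\sqrt T)$. Only the vectors $\mathbf x_i$ attached to cells then occur, and these have identity covariance. The diagonal terms have total variance $O(n\delta^2)=o(T)$. By (32),
$$
\operatorname{Var}Q(A)=\tfrac12\|A+A^\dagger\|_{L^2}^2+o(T)=\frac T{4\pi}\int|P+P^*|^2d\lambda+o(T).
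$$
Group the first summation index into blocks of $\lceil1/\delta\rceil$ cells. This writes $Q(A)$ as a sum of $(1+o(1))T$ centred variables with a fixed range of dependence. Their fourth moments are bounded by Part 1. If the limiting variance is positive, the central limit theorem for finitely dependent arrays [2] applies. If it is zero, Chebyshev's inequality suffices. ∎

## Appendix B. The pilot estimator: proof of Lemma 4

Let $l\in\{l_n,2l_n\}$, and stretch time by $n/l$. Block $j$ becomes $(j-1,j]$, and $\log\sigma_t^2=\eta_lW_t^H$, where $\eta_l=\eta(l/n)^H\asymp n^{-H/3}$. All the remainders below are in every $L^p$, uniformly over $j$ and $\mathcal D$.

Put $\tau=j-3$. For $k\in\{j-2,j-1,j\}$, Itô's formula and Burkholder's inequality give
$$
\frac{V_k}{\sigma_\tau^2}=\int_{k-1}^k\frac{\sigma_t^2}{\sigma_\tau^2}\,dt+O(l^{-1/2})
=1+\eta_l\int_{k-1}^k(W_t^H-W_\tau^H)\,dt+O(\eta_l^2+l^{-1/2}).
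$$
By (10), this ratio has bounded negative moments. Using $|\log x-(x-1)|\le(x-1)^2/x$, we get
$$
\frac{d_j}{\eta_l}=d_j^0+O\big(n^{-H/3}+n^{-(1-H)/3}\big),\qquad x_j=B_j-B_{j-1}+O(n^{-H/3}),
$$
where $d_j^0=\int_{j-1}^j(W^H_t-2W^H_{t-1}+W^H_{t-2})\,dt$.

The sequence $(d_j^0,B_j-B_{j-1})$ is stationary and Gaussian. Its covariances are summable, because the Wiener kernel of $d_j^0$ is $O((1+|j-s|)^{H-5/2})$. By (M2), its empirical second moments differ from their means by $O(n^{-1/6})$. The relevant means are
$$
\mathbb E(d_j^0)^2=\kappa(H),\qquad
\mathbb E[d_j^0(B_j-B_{j-1})]=\rho\,\Gamma_H^{1/2}\int_0^1\!\!\int_0^tg(s)\,ds\,dt=\frac{\rho\,\Gamma_H^{1/2}}{\Gamma(H+\frac52)}.
$$
Hence, for some $c>0$ that depends only on $\mathcal D$,
$$
\frac{\mathsf E(l)}{\eta_l^2}=\kappa(H)+O(n^{-3c}),\qquad\frac{\mathsf C(l)}{\eta_l}=\frac{\rho\,\Gamma_H^{1/2}}{\Gamma(H+\frac52)}+O(n^{-3c}).
$$
By Markov's inequality, these remainders exceed $n^{-2c}$ with probability $O(n^{-q})$ for every $q$. Outside that event, the definition of the pilot gives $|\widetilde\theta-\theta|\le Cn^{-2c}\log n$, which is at most $n^{-c}$ for large $n$. ∎

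## Appendix C. The information: proof of Lemma 2

Put $\lambda_0=(b^2/2)^\nu$. For $\lambda>0$, let $\mathsf w(\lambda)=|\beta|^2/\Sigma=(1+(\lambda/\lambda_0)^{1/\nu})^{-1}$. Since $\log(i\lambda)=\log\lambda+i\pi/2$, the quadratic form (5) equals
$$
\frac1\pi\int_0^\infty\Big\{2\mathsf w^2\Big(\frac{\dot b}b-\dot H\log\lambda\Big)^2+\frac{\mathsf w}{b^2}\Big[(\dot a-a\dot H\log\lambda)^2+\frac{\pi^2}4a^2\dot H^2\Big]\Big\}d\lambda. \tag{33}
$$
It is positive definite, and $\dot a$ separates from $(\dot H,\dot b)$ when $a=0$.

For $z$ near $0$, the beta integral gives
$$
\int_0^\infty\Big(\frac\lambda{\lambda_0}\Big)^z\mathsf w\,d\lambda=\frac{\lambda_0\pi\nu}{\sin(\pi\nu(1+z))},\qquad
\int_0^\infty\Big(\frac\lambda{\lambda_0}\Big)^z\mathsf w^2d\lambda=\frac{\lambda_0\pi\nu\,(1-\nu-\nu z)}{\sin(\pi\nu(1+z))}.
$$
Thus $\mathsf w$ and $\mathsf w^2$ have masses $\lambda_0\mu$ and $2H\nu\lambda_0\mu$. Taking second logarithmic derivatives at $z=0$ shows that, under the corresponding probability measures, $\log\lambda$ has variances $\mu^2$ and $\mu^2-1/(4H^2)$.

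Finally, $1/(\mathcal I(\vartheta)^{-1})_{11}$ is the minimum of (33) over $(\dot a,\dot b)$ when $\dot H=1$. This minimum is
$$
\frac{\lambda_0\mu}\pi\Big[4H\nu\Big(\mu^2-\frac1{4H^2}\Big)+\frac{a^2}{b^2}\Big(\mu^2+\frac{\pi^2}4\Big)\Big].
$$
Substituting $b^2=\Gamma_H\eta^2(1-\rho^2)$ and $a^2/b^2=\rho^2/(1-\rho^2)$ gives (2). ∎
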